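\documentclass[11pt, letterpaper]{amsart}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\bH}{\mathbb H}
\newcommand{\cS}{\mathcal S}
\newcommand{\one}{\mathbf 1}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\SO}{SO}

\title[Semiclassical measures without fractal uncertainty]
{Semiclassical Measures on Hyperbolic Manifolds without the Fractal Uncertainty Principle}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

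\begin{abstract}
Kim and Miller showed that on a compact hyperbolic $(n+1)$-manifold, the support of every semiclassical measure includes the cosphere bundle of a compact immersed totally geodesic submanifold of dimension at least $2$. We give a short proof. From the eigenfunctions we extract a single tempered distribution on $\R^n$ whose support and Fourier support are both constrained by the measure. One application of the maximum principle then takes the place of the fractal uncertainty principle. Ratner's theorem is used only to identify the submanifold.
\end{abstract}

\maketitle

\section{Introduction}\label{section:introduction}

Let $M$ be a compact connected Riemannian manifold of dimension $n+1\geq 2$ and constant curvature $-1$. A semiclassical measure (Definition~\ref{def:measure}) records where in the cosphere bundle $S^*M$ a sequence of high frequency Laplace eigenfunctions keeps its mass. Rudnick and Sarnak~\cite{RS94} conjectured that the Liouville measure is the only one.

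This paper concerns the \emph{support} of a semiclassical measure. We reprove the two main theorems of Kim and Miller~\cite{KM25} by a shorter and more elementary route.

\subsection{Main results}
Write $F^*M$ for the bundle of orthonormal coframes $q=(m,\eta_1,\dots,\eta_{n+1})$, and put $\pi_S(q)=(m,\eta_1)\in S^*M$. Let $\phi_t$ be the geodesic flow, on $S^*M$ or on $F^*M$. Let $e^{sU_1^-}$ be the unipotent flow that slides $q$ along the unstable horocycle tangent to $\eta_2$; see~\eqref{eq:flows}.

The first theorem places a whole orbit of these two flows over the support.

\begin{theorem}[{\cite[Theorem 1.1]{KM25}}]\label{thm:support}
For every semiclassical measure $\mu$ on $M$ there is a $q\in F^*M$ with
$$\pi_S\overline{\{\phi_t(e^{sU_1^-}q):t,s\in\R\}}\subset\supp\mu .$$
If $M$ is oriented, $q$ can be taken positively oriented.
\end{theorem}

The second identifies the set on the left.

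\begin{theorem}[{\cite[Theorem 1.2]{KM25}}]\label{thm:orbit}
Let $q=(m,\eta_1,\dots,\eta_{n+1})\in F^*M$. Among the compact immersed totally geodesic submanifolds having a sheet through $m$ tangent to $\eta_1$ and $\eta_2$, there is a smallest one, $\Sigma_q$, and
$$\pi_S\overline{\{\phi_t(e^{sU_1^-}q):t,s\in\R\}}=S^*\Sigma_q .$$
\end{theorem}

Our proof of Theorem~\ref{thm:support} needs only textbook tools, chiefly stationary phase, the spectral theorem, and the maximum principle. Our proof of Theorem~\ref{thm:orbit} quotes Ratner's orbit closure theorem and the ergodicity of the geodesic flow.

\subsection{Previous results}
Anantharaman~\cite{An08} and Anantharaman and Nonnenmacher~\cite{AN07} bounded the entropy of semiclassical measures from below by propagating for times logarithmic in the frequency. Dyatlov and Jin~\cite{DJ18} combined such propagation with the \emph{fractal uncertainty principle} of Bourgain and Dyatlov~\cite{BD18} to obtain full support on hyperbolic surfaces. This is the case $n=1$ of the theorems above. Their method was carried to variable curvature in~\cite{DJN22} and to complex hyperbolic quotients in~\cite{ADM24}.

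For $n\geq2$, the only earlier proof of Theorem~\ref{thm:support} that we know is the one in~\cite{KM25}. It rests on Cohen's higher-dimensional fractal uncertainty principle~\cite{Co25}, and so on a Beurling--Malliavin theorem in several variables. It extends that principle to Fourier integral operators, builds a special partition of unity, and counts words of logarithmic length in an anisotropic symbol calculus. None of these steps occurs below. In exchange, our argument gives no rates, and it does not recover the uncertainty principle for Fourier integral operators proved in~\cite{KM25}.

Several of our ideas have earlier sources. Playing the stable and unstable directions against each other through an uncertainty principle is the idea of~\cite{DJ18}. The role of lines was found in~\cite{Co25}, whose introduction also sketches the argument of~\cite{DJ18} in terms of distributions on the boundary, and lines were matched with unipotent orbits in~\cite{KM25}. Lemmas~\ref{lem:isometry} and~\ref{lem:spherical} are versions of the representation-theoretic microlocal lift of Zelditch~\cite{Ze87}; see also~\cite{SV07,NV21}.

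For $n=1$, our uncertainty principle (Proposition~\ref{prop:UP}) is a form of Beurling's gap theorem; see~\cite{Ko88}, and~\cite{Be84} for related results on spectral gaps. Its proof adapts Sjöstrand's approach~\cite{Sj82}, by Gaussian transforms and subharmonicity, to Kashiwara's watermelon theorem and the microlocal Holmgren theorem~\cite[Theorem 8.5.6]{Ho90}. The choice of a good base point in \S\ref{subsection:limit} resembles the choice of good cubes in proofs of the Logvinenko--Sereda theorem, which Jaye and Mitkovski~\cite{JM18} combine with compactness in a related setting.

Finally, closures of geodesic planes were described by Ratner~\cite{Ra91} and Shah~\cite{Sh91}. The passage from planes to the orbits in Theorem~\ref{thm:orbit} is made in~\cite{KM25} through the singular sets of Dani and Margulis, and it also follows from a general theorem of Shah and Weiss~\cite{SW00}. We use an asymptotic geodesic instead.

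\subsection{Proof outline for Theorem~\ref{thm:support}}
An eigenfunction $u_j$ of frequency $r_j$ defines an equivariant isometry $I_j:L^2(\R^n)\to L^2(F^*M)$, where $\R^n$ is the boundary of the upper half-space. Evaluating at a frame $q$ gives a distribution $\psi\mapsto I_j\psi(q)$ on $\R^n$.

Lemma~\ref{lem:decay} says that, on average over $q$, this distribution is small wherever the unstable horosphere of $q$ leaves $\supp\mu$. It also says that its Fourier transform is small wherever the stable horosphere of $\phi_{-\log r_j}(q)$ leaves $\supp\mu$. The long time $\log r_j$ costs nothing, because the geodesic flow acts on $L^2(\R^n)$ by exact dilations.

We choose good frames $q_j$, normalize, and pass to a limit. The result is a nonzero tempered distribution $f$ such that $\supp f$ lies in a stable slice of $\supp\mu$ and $\supp\hat f$ lies in an unstable slice. If $\supp f=\R^n$, then $\mu$ has full support. If not, Proposition~\ref{prop:UP} shows that $\supp\hat f$, seen from far away, contains a line. Zooming out is again the geodesic flow, and the line becomes the required unipotent orbit.

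\subsection{Structure of the paper}
\begin{itemize}
\item In \S\ref{section:preliminaries}, we fix notation and construct $I_j$.
\item In \S\ref{section:orbit}, we prove Theorem~\ref{thm:orbit}. Later sections do not depend on it.
\item In \S\ref{section:UP}, we prove the uncertainty principle.
\item In \S\ref{section:reduction}, we derive Theorem~\ref{thm:support} from Lemma~\ref{lem:decay}.
\item In \S\ref{section:decay}, we establish that lemma.
\end{itemize}

\section{Preliminaries}\label{section:preliminaries}

\subsection{Hyperbolic manifolds}
We identify vectors with covectors by the metric. Let $\bH=\{z=(x,y):x\in\R^n,\ y>0\}$ be the upper half-space, with base point $o=(0,1)$ and boundary $\R^n\cup\{\infty\}$. Its full isometry group $G$ contains the rotations of $\R^n$ and the maps
$$\tau_x(z)=z+(x,0),\qquad d_T(z)=Tz\quad(T>0),\qquad \sigma(z)=z^*\coloneqq z/|z|^2 .$$

We regard a frame $q\in F^*M$ as the Riemannian covering $q:\bH\to M$ that sends the frame $(-\partial_y,\partial_{x_1},\dots,\partial_{x_n})$ at $o$ to it. Both orientations are allowed. Then $G$ acts transitively on the compact space $F^*M$ by $qg=q\circ g$, and the stabilizer of $q$ is its deck group. The action preserves the measure $dq$ given by volume on $M$ and Haar probability measure on the fibers. Hence $R(g)F(q)=F(qg)$ is a unitary representation on $L^2(F^*M)$. The two flows are
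\begin{equation}\label{eq:flows}
\phi_t(q)=qd_{e^{-t}},\qquad e^{sU_1^-}q=q\tau_{-se_1}.
\end{equation}

Let $[b,b']$ be the oriented geodesic running from the boundary point $b$ to the boundary point $b'$. We topologize geodesics by their endpoints. For an oriented geodesic $\gamma$ in $\bH$, let $q\gamma\subset S^*M$ be the set of unit tangent vectors of $q\circ\gamma$, which is one orbit of $\phi_t$. Since $\pi_S(q)\in q[\infty,0]$,
\begin{equation}\label{eq:fan}
\pi_S\{\phi_t(e^{sU_1^-}q):t,s\in\R\}=\bigcup_{s\in\R}q[\infty,se_1].
\end{equation}
Composing $q$ with the reflection $x_1\mapsto-x_1$ reverses its orientation and preserves this set. We may therefore ignore orientations in Theorem~\ref{thm:support}.

\subsection{Semiclassical definitions}
Let $\operatorname{Op}_h$ be a standard semiclassical quantization on $M$, as in~\cite[Chapter 14]{Zw12}.

\begin{definition}\label{def:measure}
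A measure $\mu$ on $T^*M$ is a \emph{semiclassical measure} if there are $h_j\to0^+$ and $u_j$ with $-h_j^2\Delta u_j=u_j$ and $\|u_j\|_{L^2}=1$, such that $\langle\operatorname{Op}_{h_j}(a)u_j,u_j\rangle\to\int a\,d\mu$ for all $a\in C_c^\infty(T^*M)$.
\end{definition}

Fix such $\mu$ and $u_j$. Then $\mu$ is a $\phi_t$-invariant probability measure on $S^*M$~\cite[Chapter 5]{Zw12}. If $Q$ is a semiclassical differential operator with principal symbol $a$, defined near the support of $b\in C^\infty(M)$, then
\begin{equation}\label{eq:differential}
\int_M b\,|Qu_j|^2\to\int_{S^*M}b\,|a|^2\,d\mu .
\end{equation}
To see this, apply the definition to $Q^*bQ\chi(-h_j^2\Delta)$, where $\chi\in C_c^\infty(\R)$ and $\chi(1)=1$.

By invariance, each $q\gamma$ is either contained in $\supp\mu$ or disjoint from it. Testing on the tangent vector of $\gamma$ nearest to $o$, we see that
\begin{equation}\label{eq:closed}
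\{(q,\gamma):q\gamma\subset\supp\mu\}\quad\text{is closed.}
\end{equation}

\begin{definition}
Let $B\subset F^*M$ be compact. A geodesic $\gamma$ is \emph{$B$-free} if $q\gamma\cap\supp\mu=\emptyset$ for all $q\in B$.
\end{definition}

By~\eqref{eq:closed}, this property survives a small change of $\gamma$ together with a small enlargement of $B$.

We write $\hat\psi(x)=(2\pi)^{-n/2}\int e^{-ix\cdot\xi}\psi(\xi)\,d\xi$ for the Fourier transform and $\check\psi$ for its inverse. For $f\in\cS'(\R^n)$ we put $\hat f(\psi)=f(\hat\psi)$.

\subsection{The representation generated by an eigenfunction}
After discarding finitely many $j$, write $h_j^{-2}=n^2/4+r_j^2$ with $r_j>0$, and put $\lambda_j=n/2+ir_j$. Note that $h_jr_j\to1$. We often drop the index $j$. The formula
$$\rho(g^{-1})v(x)=|g'(x)|^{\lambda}\,v(gx)$$
defines a unitary representation of $G$ on $L^2(\R^n)$, where $|g'|$ is the conformal factor of $g$ on the boundary. For $z=(x',y)\in\bH$, set
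$$P(z,x)=\frac{y}{y^2+|x-x'|^2},\qquad v_z=c\,P(z,\cdot)^{\lambda}\in L^2(\R^n),\qquad u_z(q)=u(q(z)),$$
where $c=c(n)>0$ makes $\|v_o\|=1$. The identity $P(gz,gx)|g'(x)|=P(z,x)$ gives $\rho(g)v_z=v_{gz}$. Clearly $R(g)u_z=u_{gz}$.

\begin{lemma}\label{lem:isometry}
There is a linear isometry $I=I_j:L^2(\R^n)\to L^2(F^*M)$ with $Iv_z=u_z$ for all $z\in\bH$ and $I\rho(g)=R(g)I$ for all $g\in G$.
\end{lemma}

\begin{proof}
As functions of $z$, both $v_z$ and $u_z$ are eigenfunctions of $-\Delta_{\bH}$ with eigenvalue $\lambda(n-\lambda)=h^{-2}$. So $\langle v_z,v_o\rangle$ and $\langle u_z,u_o\rangle$ are eigenfunctions that are radial about $o$ and equal to $1$ there. The radial equation has only one such smooth solution, so they agree. By equivariance, $\langle v_z,v_{z'}\rangle=\langle u_z,u_{z'}\rangle$ for all $z,z'$. Thus $v_z\mapsto u_z$ extends to an equivariant isometry on the closed span of the $v_z$.

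Suppose $\psi$ is orthogonal to this span, that is, to all translates of all dilates of $v_o$. Then for each $y>0$ we have $\hat\psi(\xi)\overline{\hat v_o(y\xi)}=0$ for almost every $\xi$. As $\hat v_o$ is radial and nonzero, $\int_0^\infty|\hat v_o(y\xi)|^2\,dy>0$ for all $\xi\neq0$. Fubini's theorem gives $\psi=0$.
\end{proof}

In particular, for compact $B\subset F^*M$ and $g\in G$,
\begin{equation}\label{eq:move}
\|I\rho(g)v\|_{L^2(B)}=\|Iv\|_{L^2(Bg)},\qquad g\gamma\text{ is $B$-free}\iff\gamma\text{ is $Bg$-free}.
\end{equation}

\section{Totally geodesic submanifolds and orbit closures}\label{section:orbit}

Let $\Pi=\{(se_1,y):s\in\R,\ y>0\}\subset\bH$. In the hyperboloid model, $\Pi$ is cut out by a subspace $V\subset\R^{1,n+1}$ of signature $(1,2)$. The group $W=\SO_0(V)$, acting trivially on $V^\perp$, is generated by unipotent one-parameter subgroups and contains $AU\coloneqq\{\tau_{se_1}d_T:s\in\R,\ T>0\}$. By~\eqref{eq:flows}, our task is to compute $\pi_S(\overline{qAU})$. We quote the following theorem.

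\begin{theorem}[Ratner~\cite{Ra91}]\label{thm:Ratner}
Let $\Lambda$ be a lattice in a connected Lie group $L$, and let $W\subset L$ be a connected subgroup generated by $\operatorname{Ad}$-unipotent one-parameter subgroups. For each $q\in\Lambda\backslash L$ there is a closed connected subgroup $H\supset W$ with $\overline{qW}=qH$.
\end{theorem}

\begin{proof}[Proof of Theorem~\ref{thm:orbit}]
1. Apply Theorem~\ref{thm:Ratner} to the component of $q$ in $F^*M$, obtaining $\overline{qW}=qH$. We claim that $H$ preserves a subspace $V'\supset V$ and contains $\SO_0(V')$. With $E=V^\perp$, the Lie algebra of $G$ is
$$\Lambda^2(V\oplus E)=\Lambda^2V\oplus(V\wedge E)\oplus\Lambda^2E .$$
The Lie algebra $\mathfrak h$ of $H$ contains the first summand. As a $W$-module, the second summand is a sum of copies of the absolutely irreducible module $V$, and the third is trivial. Hence $\mathfrak h=\Lambda^2V\oplus(V\wedge E')\oplus\mathfrak c$ for some subspaces $E'\subset E$ and $\mathfrak c\subset\Lambda^2E$. From $[\mathfrak c,V\wedge E']\subset\mathfrak h$ we get $\mathfrak cE'\subset E'$. Brackets of elements of $V\wedge E'$ give $\Lambda^2E'\subset\mathfrak h$. So $V'=V\oplus E'$ has both properties.

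2. Let $\Pi'\supset\Pi$ be the geodesic subspace cut out by $V'$, and let $\Gamma$ be the deck group of $q$. By Step 1, $H$ acts transitively on $S^*\Pi'$. The closed orbit $qH\simeq(\Gamma\cap H)\backslash H$ is compact. Therefore $\Sigma_q\coloneqq(\Gamma\cap H)\backslash\Pi'$ is a compact hyperbolic manifold, $q$ immerses it totally geodesically in $M$, and
$$\pi_S(\overline{qW})=S^*\Sigma_q ,$$
where we identify $S^*\Sigma_q$ with its image in $S^*M$. If $\Sigma$ is any submanifold as in the theorem, then $S^*\Sigma$ is closed and contains the set $\pi_S(qW)$ of unit vectors tangent to $q(\Pi)$. It therefore contains $S^*\Sigma_q$, so $\Sigma_q$ is the smallest.

3. Put $Z=\overline{qAU}$. Clearly $\pi_S(Z)\subset S^*\Sigma_q$. Since $AU$ is transitive on $\Pi$, we have $W=AU\cdot K_W$, where $K_W$ is the stabilizer of $o$ in $W$. As $K_W$ is compact, $\overline{qW}=ZK_W$.

The geodesic flow of $\Sigma_q$ is ergodic~\cite{Mo66}, so some geodesic accumulates on all of $S^*\Sigma_q$ both in forward and in backward time. One of its tangent vectors is $\pi_S(q_1k)$ with $q_1\in Z$ and $k\in K_W$. The geodesic is then $q_1\gamma$, where $\gamma=k[\infty,0]\subset\Pi$. After reversing $\gamma$ if necessary, its forward endpoint is not $\infty$, so it is $se_1$ for some $s$. Now $q_1[\infty,se_1]$ is forward asymptotic to $q_1\gamma$, so it too accumulates on all of $S^*\Sigma_q$. It lies in the compact set $\pi_S(Z)$, by~\eqref{eq:fan} and the $AU$-invariance of $Z$. Hence $\pi_S(Z)=S^*\Sigma_q$.
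\end{proof}

\section{Uncertainty principle}\label{section:UP}

If a distribution vanishes on some open set, then its Fourier support cannot have proportionally large holes along every line through the origin.

\begin{proposition}\label{prop:UP}
Let $f\in\cS'(\R^n)$ be nonzero, with $\supp f\neq\R^n$. Then there is a unit vector $e\in\R^n$ such that
$$\dist(Te,\supp\hat f)=o(|T|)\quad\text{as }T\to\pm\infty .$$
\end{proposition}

\begin{proof}
1. Put $X=\supp f$ and $Y=\supp\hat f$. For $T\geq1$, define an entire function of $\zeta\in\C^n$ by
$$F_T(\zeta)=\Big(\frac T{2\pi}\Big)^{n/2}f\big(\xi'\mapsto e^{-T(\zeta-\xi')^2/2}\big)
=(2\pi)^{-n/2}\hat f\big(x\mapsto e^{i\zeta\cdot x-|x|^2/2T}\big),$$
where $\zeta^2=\sum\zeta_k^2$. On $\R^n$ this is a Gaussian mollification of $f$, so it tends to $f$ in distributions as $T\to\infty$. We claim that, locally uniformly in $\zeta=\xi+i\theta$,
\begin{equation}\label{eq:gauss}
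\frac2T\log|F_T(\xi+i\theta)|\leq|\theta|^2-\max\big\{\dist(\xi,X),\ \dist(-\theta,Y/T)\big\}^2+o(1).
\end{equation}
Indeed, the two test functions have modulus $e^{T(|\theta|^2-\varrho^2)/2}$, with $\varrho=|\xi-\xi'|$ and $\varrho=|\theta+x/T|$ respectively. Multiply the first by a cutoff equal to $1$ near $X$ and supported within $1/T$ of $X$. Multiply the second by a cutoff equal to $1$ near $Y$ and supported within $1$ of $Y$. The derivatives of order $k$ of these cutoffs can be taken $O(T^k)$. Since $f$ and $\hat f$ are tempered, for either of the two distances $D$ in~\eqref{eq:gauss} we obtain
$$|F_T(\zeta)|\leq CT^Ce^{T|\theta|^2/2}\sup_{\varrho\geq(D-1/T)_+}(1+\varrho)^Ce^{-T\varrho^2/2}
\leq C'T^Ce^{T|\theta|^2/2-(T-1)(D-1/T)_+^2/2}.$$
As $X$ and $Y$ are nonempty, $D$ stays bounded, and~\eqref{eq:gauss} follows.

2. Take $\xi_1\notin X$ and a point $\xi_0\in X$ nearest to it. Put $e=(\xi_1-\xi_0)/|\xi_1-\xi_0|$, so that
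\begin{equation}\label{eq:normal}
\dist(\xi_0+se,X)=s\quad\text{for }0\leq s\leq|\xi_1-\xi_0| .
\end{equation}
Suppose the conclusion fails for this $e$. Then there are a sign $\kappa\in\{\pm1\}$, a number $\delta$ with $0<\delta\leq\min(1,|\xi_1-\xi_0|)$, and a sequence of $T\to+\infty$ along which
\begin{equation}\label{eq:hole}
\dist(-\kappa e,Y/T)\geq2\delta .
\end{equation}

Let $0<\eps<\delta/2$, and let $\xi\in\R^n$ satisfy $|\xi-\xi_0|\leq\eps^2$. On the rectangle $-\eps\leq s\leq\delta-\eps$, $|t|\leq1$, consider the subharmonic function
$$v(s+it)=\frac2T\log|F_T(\xi+(s+it)e)|+s^2-t^2 .$$
By~\eqref{eq:gauss} and~\eqref{eq:normal}, for large $T$ and uniformly in $\xi$,
$$v\leq s^2-(s-\eps^2)_+^2+o(1)\leq3\eps^2\quad\text{on the whole rectangle.}$$
By~\eqref{eq:gauss} and~\eqref{eq:hole}, for large $T$ in our sequence,
$$v\leq\delta^2-4\delta^2+o(1)\leq-\delta^2\quad\text{on the side }t=\kappa .$$
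The harmonic function
$$\beta(s+it)=\sin\frac{\pi(s+\eps)}\delta\cdot\frac{\sinh(\pi(1+\kappa t)/\delta)}{\sinh(2\pi/\delta)}$$
is at most $1$ on that side and vanishes on the other three. The maximum principle gives $v\leq3\eps^2-\delta^2\beta$. At the origin this reads
$$\frac2T\log|F_T(\xi)|\leq3\eps^2-\delta^2\,\frac{\sinh(\pi/\delta)}{\sinh(2\pi/\delta)}\,\sin\frac{\pi\eps}\delta .$$
Fix $\eps$ so small that the right side is negative. Then $F_T\to0$ uniformly on $\{|\xi-\xi_0|\leq\eps^2\}$ along our sequence. So $f$ vanishes near $\xi_0$, which contradicts $\xi_0\in X$.
\end{proof}

\section{Proof of Theorem~\ref{thm:support} up to Lemma~\ref{lem:decay}}\label{section:reduction}

All the information we need about $\mu$ and $I_j$ is in the next lemma, which is proved in \S\ref{section:decay}. Recall that $\xi^*=\xi/|\xi|^2$.

\begin{lemma}\label{lem:decay}
Let $B\subset F^*M$ be compact and let $\psi\in C_c^\infty(\R^n\setminus0)$.
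\begin{enumerate}
\item If $[\infty,x]$ is $B$-free for all $x\in\supp\psi$, then $\int\one_B(q)\,|I_j\psi(q)|^2\,dq\to0$.
\item If $[2\xi^*,0]$ is $B$-free for all $\xi\in\supp\psi$, then $\int\one_B(qd_{r_j})\,|I_j\check\psi(q)|^2\,dq\to0$.
\end{enumerate}
\end{lemma}

\subsection{A limiting distribution}\label{subsection:limit}
We turn this averaged decay into exact vanishing.

\begin{proposition}\label{prop:limit}
There are frames $q,q'\in F^*M$ and a nonzero $f\in\cS'(\R^n)$ such that
\begin{align}
q[\infty,x]&\subset\supp\mu\quad\text{for all }x\in\supp\hat f\setminus0,\label{eq:unstable}\\
q'[2\xi^*,0]&\subset\supp\mu\quad\text{for all }\xi\in\supp f\setminus0.\label{eq:stable}
\end{align}
\end{proposition}

\begin{proof}
1. Let $(\varphi_\alpha)_{\alpha\in\mathbb N_0^n}$ be the orthonormal Hermite basis of $L^2(\R^n)$. Put
$$\|\psi\|_*^2=\sum_\alpha(1+|\alpha|)^{n+1}|\langle\psi,\varphi_\alpha\rangle|^2,\qquad
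N_j(q)=\sum_\alpha(1+|\alpha|)^{-n-1}|I_j\varphi_\alpha(q)|^2 .$$
The norm $\|\cdot\|_*$ is continuous on $\cS(\R^n)$. Since $I_j$ is an isometry, $C_0\coloneqq\int N_j\,dq$ is finite and independent of $j$. For $\psi\in\cS$ we use the representative $I_j\psi(q)=\sum_\alpha\langle\psi,\varphi_\alpha\rangle I_j\varphi_\alpha(q)$. Wherever $N_j(q)<\infty$, it is linear in $\psi$ and satisfies
\begin{equation}\label{eq:tempered}
|I_j\psi(q)|^2\leq N_j(q)\|\psi\|_*^2 .
\end{equation}

2. Fix a countable family $\mathcal B$ of compact subsets of $F^*M$ that contains a neighborhood base at every point. Fix a nonzero $\chi\geq0$ in $C_c^\infty(\R^n)$, and let $\mathcal D$ be the set of its rational translates of rational dilates, normalized in $L^2$. Countably many instances of Lemma~\ref{lem:decay}(1) and (2) have $B\in\mathcal B$ and $\psi\in\mathcal D$ satisfying the hypothesis. List their integrands as $E_{j,1},E_{j,2},\dots$, and put
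$$E_j=\sum_k2^{-k}E_{j,k},\qquad\eps_j=\frac1j+\int E_j\,dq .$$
Each $\int E_{j,k}\,dq$ is at most $1$ and tends to $0$ as $j\to\infty$, so $\eps_j\to0$. Moreover,
$$\int\big(N_j+\eps_j^{-1}E_j\big)\,dq<C_0+1=(C_0+1)\int|I_j\varphi_0|^2\,dq .$$
Hence there is a frame $q_j$ with
\begin{equation}\label{eq:good}
N_j(q_j)+\eps_j^{-1}E_j(q_j)<(C_0+1)\,|I_j\varphi_0(q_j)|^2 .
\end{equation}

Define $\ell_j(\psi)=I_j\psi(q_j)/I_j\varphi_0(q_j)$. Then $\ell_j(\varphi_0)=1$, and $|\ell_j(\psi)|^2\leq(C_0+1)\|\psi\|_*^2$ by~\eqref{eq:tempered} and~\eqref{eq:good}. Along a subsequence,
$$\ell_j\to\ell\neq0\ \text{ weakly in }\cS'(\R^n),\qquad q_j\to q,\qquad q_jd_{r_j}\to q' .$$
Set $f(\psi)=\ell(\check\psi)$, so that $\hat f=\ell$.

3. Suppose $x\neq0$ and $q[\infty,x]\not\subset\supp\mu$. By~\eqref{eq:closed}, there are neighborhoods $B\in\mathcal B$ of $q$ and $O\subset\R^n\setminus0$ of $x$ such that $[\infty,x']$ is $B$-free for all $x'\in O$. If $\psi\in\mathcal D$ is supported in $O$, then $\one_B|I_j\psi|^2=E_{j,k}$ for some $k$ independent of $j$. For large $j$ we have $q_j\in B$, so~\eqref{eq:good} gives
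$$|\ell_j(\psi)|^2\leq2^k(C_0+1)\eps_j\to0 .$$
Thus $\ell$ annihilates every $\psi\in\mathcal D$ supported in $O$. Its mollifications by $\chi$ at small rational scales then vanish on a fixed neighborhood of $x$, so $x\notin\supp\hat f$. This proves~\eqref{eq:unstable}. The same argument with $q_jd_{r_j}\to q'$ and the integrands of Lemma~\ref{lem:decay}(2) shows that $f(\psi)=\ell(\check\psi)=0$ for the corresponding $\psi$, which proves~\eqref{eq:stable}.
\end{proof}

\subsection{End of the proof}
\begin{proof}[Proof of Theorem~\ref{thm:support} assuming Lemma~\ref{lem:decay}]
Take $f,q,q'$ from Proposition~\ref{prop:limit}.

Suppose first that $\supp f=\R^n$. By~\eqref{eq:stable} and~\eqref{eq:closed}, $q'\gamma\subset\supp\mu$ for every geodesic $\gamma$ ending at $0$. The same then holds for every $\gamma$ ending in the orbit of $0$ under the deck group of $q'$. That group is cocompact, so the orbit is dense in the boundary. By~\eqref{eq:closed}, $\supp\mu=S^*M$, and any frame will do.

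Otherwise, take $e$ from Proposition~\ref{prop:UP}. Choose $T_k\to\infty$ such that $qd_{T_k}$ converges to a frame $q_\infty$. For each real $s\neq0$ there are points $x_k\in\supp\hat f$ with $x_k/T_k\to se$. By~\eqref{eq:unstable}, for large $k$,
$$(qd_{T_k})[\infty,x_k/T_k]=q[\infty,x_k]\subset\supp\mu .$$
By~\eqref{eq:closed}, $q_\infty[\infty,se]\subset\supp\mu$ for all $s\neq0$, and hence also for $s=0$. Compose $q_\infty$ with an orthogonal map of $\R^n$ taking $e_1$ to $e$. For the resulting frame, the set~\eqref{eq:fan} lies in $\supp\mu$. Since $\pi_S^{-1}(\supp\mu)$ is closed, the theorem follows.
\end{proof}

\section{Proof of Lemma~\ref{lem:decay}}\label{section:decay}

Lemma~\ref{lem:decay} concerns families of geodesics with a common endpoint. We first treat families through a common interior point, where $I$ is given by differential operators. We then pass to other families by a convolution.

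\subsection{Geodesics through a point}
For $z\in\bH$ and $x\in\R^n$, let $\gamma_z(x)$ be the geodesic through $z$ that ends at $x$.

\begin{lemma}\label{lem:spherical}
Let $B\subset F^*M$ be compact, $z\in\bH$, and $\chi\in C_c(\R^n)$. If $\gamma_z(x)$ is $B$-free for all $x\in\supp\chi$, then $\|I(\chi P(z,\cdot)^{ir})\|_{L^2(B)}\to0$.
\end{lemma}

\begin{proof}
By~\eqref{eq:move} with $g=\tau_{x'}d_y$, where $z=(x',y)$, we may assume $z=o$. The vector
$$\omega(x)=\nabla_z\log P(z,x)\big|_{z=o}=\frac{(2x,\ |x|^2-1)}{|x|^2+1}\in\mathbb S^n$$
is the unit tangent of $\gamma_o(x)$ at $o$. Each $z$-derivative of $\log P$ at $o$ of positive order is bounded in $x$, and $-ih\lambda\to1$. So for every polynomial $p$ on $\R^{n+1}$,
$$p(-ih\partial_z)v_z\big|_{z=o}=(p\circ\omega+o(1))\,v_o,$$
with $o(1)$ uniform on $\R^n$. Applying the isometry $I$, we find
$$I((p\circ\omega)v_o)(q)=p(-ih\partial_z)(u\circ q)(o)+o(1)\quad\text{in }L^2(F^*M).$$

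Along a smooth local section $m\mapsto q(m)$ of $F^*M$, the main term on the right is a semiclassical differential operator applied to $u$. Its principal symbol is $p(q(m)^*\eta)$, where $q^*\eta\in T_o^*\bH=\R^{n+1}$ is the pullback of $\eta\in T_m^*M$. Apply~\eqref{eq:differential} to each section $q(m)k$ with $k$ in the stabilizer of $o$, and integrate over $k$ by bounded convergence. With a partition of unity on $M$, this gives, for all $b\in C^\infty(F^*M)$,
\begin{equation}\label{eq:lift}
\int b\,|I((p\circ\omega)v_o)|^2\,dq\to\int_{S^*M}\int_{F^*_mM}b(q)\,|p(q^*\eta)|^2\,dq\,d\mu(m,\eta).
\end{equation}
Since $\|I((p\circ\omega)v_o)\|\leq\sup_{\mathbb S^n}|p|$, the Stone--Weierstrass theorem extends~\eqref{eq:lift} to all $p\in C(\mathbb S^n)$.

Choose $p\in C(\mathbb S^n)$, supported in $\omega(\supp\chi)$, with $(p\circ\omega)v_o=\chi P(o,\cdot)^{ir}$. Choose $b\geq\one_B$ supported so close to $B$ that $\gamma_o(x)$ is $(\supp b)$-free for all $x\in\supp\chi$. If $b(q)p(q^*\eta)\neq0$, then $(m,\eta)\in q\gamma_o(x)$ for one such $x$, so $(m,\eta)\notin\supp\mu$. The limit in~\eqref{eq:lift} is therefore zero.
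\end{proof}

\subsection{Changing the phase}
For $a\in C_c^\infty(\R^n)$ and a real function $\Phi$ that is smooth near $\supp a$, put
$$w(a,\Phi)(x)=\Big(\frac r{2\pi}\Big)^{n/2}\int e^{ir(x\cdot\xi-\Phi(\xi))}a(\xi)\,d\xi .$$
Its $L^2$ norm is $\|a\|_{L^2}$.

We use stationary phase in the following form. Let $S$ be smooth and real on an open set $O\subset\R^n$, and suppose $\nabla S:O\to O'$ is a diffeomorphism. The Legendre transform $\Psi$ of $S$, defined by $\Psi(\nabla S(x))=x\cdot\nabla S(x)-S(x)$, satisfies $\nabla\Psi=(\nabla S)^{-1}$. If $\chi\in C_c^\infty(O)$ and $a\in C_c^\infty(O')$ are related by $a\circ\nabla S=e^{i\pi\sgn(S'')/4}|\det S''|^{-1/2}\chi$, then
\begin{equation}\label{eq:stationary}
\|\chi e^{irS}-w(a,\Psi)\|_{L^2(\R^n)}=O(r^{-1}).
\end{equation}
Indeed, the function $(r/2\pi)^{n/2}\int e^{ir(S(x)-x\cdot\xi)}\chi(x)\,dx$ equals $ae^{-ir\Psi}+O(r^{-1})$ on a neighborhood of $\supp a$. Outside that neighborhood it is $O((r+r|\xi|)^{-N})$ for all $N$; see~\cite[\S7.7]{Ho90}. Plancherel's theorem then gives~\eqref{eq:stationary}.

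To a point $(x,\xi)$ with $\xi\neq0$ we attach the geodesic
$$\gamma(x,\xi)=[x+2\xi^*,\,x].$$
This is consistent with Lemma~\ref{lem:spherical}. If $z=(x',y)$ and $S=\log P(z,\cdot)$, then
$$2(\nabla S(x))^*=\frac{y^2+|x'-x|^2}{|x'-x|^2}\,(x'-x)$$
is the diameter of the semicircle $\gamma_z(x)$, drawn from $x$. Thus
\begin{equation}\label{eq:through}
\gamma(x,\nabla S(x))=\gamma_z(x)\quad\text{for }x\neq x'.
\end{equation}

\begin{lemma}\label{lem:phase}
Let $B\subset F^*M$ be compact, $a\in C_c^\infty(\R^n\setminus0)$, and $\Phi\in C^\infty(\R^n\setminus0;\R)$. If $\gamma(\nabla\Phi(\xi),\xi)$ is $B$-free for all $\xi\in\supp a$, then $\|Iw(a,\Phi)\|_{L^2(B)}\to0$.
\end{lemma}

\begin{proof}
1. Fix $\xi_0\in\supp a$, and put $x_0=\nabla\Phi(\xi_0)$ and $\gamma_0=\gamma(x_0,\xi_0)$. By a partition of unity, it is enough to find a neighborhood $O'$ of $\xi_0$ such that the conclusion holds for every $a\in C_c^\infty(O')$. Choose $\eps>0$ so that $\gamma_0$ is $B'$-free, where
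$$B'=\{q\tau_x:q\in B,\ |x|\leq\eps\}.$$

Pick a point $z=(x',y)$ on the semicircle $\gamma_0$ other than its top, so that $|x_0-x'|\neq y$. Let $S=\log P(z,\cdot)$. By~\eqref{eq:through}, $\nabla S(x_0)=\xi_0$. Also
$$\det S''(x_0)=\frac{(-2)^n\,(y^2-|x_0-x'|^2)}{(y^2+|x_0-x'|^2)^{n+1}}\neq0 .$$
So $\nabla S$ maps a neighborhood $O$ of $x_0$ diffeomorphically onto a neighborhood $O'\subset\R^n\setminus0$ of $\xi_0$. The Legendre transform $\Psi$ of $S$ has $\nabla\Psi(\xi_0)=x_0=\nabla\Phi(\xi_0)$. Shrink $O$ so that $\gamma_z(x)$ is $B'$-free for all $x\in O$, and $|\nabla\Phi-\nabla\Psi|\leq\eps/2$ on $O'$. For $a\in C_c^\infty(O')$, Lemma~\ref{lem:spherical} and~\eqref{eq:stationary} give
\begin{equation}\label{eq:reference}
\|Iw(a,\Psi)\|_{L^2(B')}\to0 .
\end{equation}

2. Take $\tilde a\in C_c^\infty(O';[0,1])$ equal to $1$ on $\supp a$. Then $w(a,\Phi)=k*w(a,\Psi)$, where
$$k(x)=\Big(\frac r{2\pi}\Big)^{n}\int e^{ir(x\cdot\xi-\Phi(\xi)+\Psi(\xi))}\tilde a(\xi)\,d\xi .$$
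Since $\rho(\tau_x)v=v(\cdot-x)$, equivariance gives
$$Iw(a,\Phi)=\mathcal K\,Iw(a,\Psi),\qquad\mathcal K=\int k(x)R(\tau_x)\,dx .$$
By the spectral theorem for the unitary representation $x\mapsto R(\tau_x)$ of $\R^n$,
$$\|\mathcal K\|\leq\sup_\xi\Big|\int k(x)e^{-irx\cdot\xi}\,dx\Big|=\sup\tilde a\leq1 .$$
Split $Iw(a,\Psi)$ into its parts on and off $B'$. For $|x|\leq\eps$, the image of the second part under $R(\tau_x)$ vanishes on $B$. Hence
$$\|Iw(a,\Phi)\|_{L^2(B)}\leq\|Iw(a,\Psi)\|_{L^2(B')}+\|a\|_{L^2}\int_{|x|>\eps}|k(x)|\,dx .$$
The first term tends to $0$ by~\eqref{eq:reference}. For $|x|>\eps$, the phase in $k$ has $\xi$-gradient of length at least $|x|/2$. Integration by parts gives $|k(x)|\leq C_Nr^n(r|x|)^{-N}$ there, for all $N$. So the second term tends to $0$ as well.
\end{proof}

\subsection{Geodesics with a common endpoint}
\begin{proof}[Proof of Lemma~\ref{lem:decay}]
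(1) We have $\rho(\sigma)\psi=\chi e^{irS}$, with $\chi(x)=|x|^{-n}\psi(x^*)$ and $S(x)=-2\log|x|$. The map $\nabla S(x)=-2x^*$ is a diffeomorphism of $\R^n\setminus0$, and
$$\gamma(x,\nabla S(x))=[0,x]=\sigma[\infty,x^*].$$
By the hypothesis and~\eqref{eq:move}, this geodesic is $B\sigma$-free for all $x\in\supp\chi$. Now~\eqref{eq:move}, \eqref{eq:stationary}, and Lemma~\ref{lem:phase} give
$$\|I\psi\|_{L^2(B)}=\|I(\chi e^{irS})\|_{L^2(B\sigma)}\to0 .$$

(2) We have $w(\psi,0)(x)=r^{n/2}\check\psi(rx)=r^{-ir}\rho(d_r^{-1})\check\psi(x)$ and $\gamma(0,\xi)=[2\xi^*,0]$. By~\eqref{eq:move} and Lemma~\ref{lem:phase} with $\Phi=0$,
\[
\int\one_B(qd_r)\,|I\check\psi(q)|^2\,dq=\|Iw(\psi,0)\|_{L^2(B)}^2\to0 .\qedhere
\]
\end{proof}

This completes the proof of Theorem~\ref{thm:support}.

\end{document}
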